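\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\ch}{\mathcal H}
\newcommand{\cq}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\me}[1]{\mathrm e^{#1}}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

\title{Asymptotic completeness for $N$-particle Hardy operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for $\sum_j(-\Delta_j)^{\alpha/2}-\sum_{j<l}\kappa_{jl}|x_j-x_l|^{-\alpha}$ for every number of particles, every dimension $d\geq2$, and every $1<\alpha<2$. Repulsive couplings are arbitrary. Attractive couplings may take up a fraction of the admissible range which is positive for each $\alpha$ and tends to one as $\alpha\to2$. Every attractive pair has infinitely many bound states, so this is a scattering problem with non-quadratic dispersion and infinitely many channels. We make no spectral assumptions on subsystems. In place of Galilean invariance, the proof uses a cluster center built from the generators of dilations and rotations, which moves exactly freely.
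\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $d,N\geq2$ and $1<\alpha<2$, and write $p_j=-i\nabla_{x_j}$. We study the long-time behavior of the evolution generated by
\begin{equation}
H=T-U,\qquad T=\sum_{j=1}^N|p_j|^\alpha,\qquad U=\sum_{j<l}\frac{\kappa_{jl}}{|x_j-x_l|^\alpha}
\end{equation}
in $\ch=L^2(\R^{dN})$, where $\kappa_{jl}=\kappa_{lj}\in\R$. Ishida and Merz \cite{IM} proved asymptotic completeness for the one-particle Hardy operator $|p|^\alpha-\kappa|x|^{-\alpha}$ with $\alpha>1$, and showed that its wave operators do not exist for $\alpha\leq1$, $\kappa\neq0$. They proposed the scattering theory of $H$ as a further goal.

That problem is an instance of a long-standing one. The known proofs of $N$-body asymptotic completeness use that the kinetic energy is quadratic. For other dispersion relations, completeness is regarded as open from three particles on; see, e.g., \cite{BS,DyG,Kr}.

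\subsection{Definition and spectral properties of $H$}

Let $\theta\geq0$ be the smallest number such that
\begin{equation}\label{eq:theta}
\sum_{j<l}\frac{(\kappa_{jl})_+}{|x_j-x_l|^\alpha}\leq\theta\,T .
\end{equation}
The Hardy inequality $\kappa_{\rm c}|x|^{-\alpha}\leq|p|^\alpha$ \cite{He} gives $\theta\leq\max_j\sum_{l\neq j}(\kappa_{jl})_+/(2\kappa_{\rm c})$. If no coupling is negative, then by scaling $H$ is bounded from below exactly when $\theta\leq1$. We always assume $\theta<1$. Then $H\geq(1-\theta)T$ is selfadjoint with form domain $\cq=H^{\alpha/2}(\R^{dN})$.

A \emph{cluster} is a nonempty set $C\subset\{1,\dots,N\}$. We write $H_C$ for the Hamiltonian of the particles in $C$ and $P_C=\sum_{j\in C}p_j$. Testing \eqref{eq:theta} with widely spread spectators shows that it also holds for $C$. In relative coordinates, $H_C=\int^\oplus H_C(P)\,dP$. Let $e$ be a fixed unit vector. A rotation followed by a dilation gives a unitary equivalence
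\begin{equation}\label{eq:fiber}
H_C(P)\cong|P|^\alpha H_C(e),\qquad P\neq0 .
\end{equation}
We introduce the \emph{mass} and the \emph{velocity} of $C$,
\begin{equation}
M_C=\big(|P_C|^\alpha H_C^{-1}\big)^{1/(\alpha-1)},\qquad V_C=\alpha H_C|P_C|^{-2}P_C .
\end{equation}
The operator $M_C$ is bounded, and $M_C=1$ for a single particle. On the eigenspace $M_C=m$ we have $H_C=m^{1-\alpha}|P_C|^\alpha$, and $V_C$ is the group velocity. By \eqref{eq:fiber}, the closed span $\ch_C^{\rm b}$ of the eigenvectors of $M_C$ consists of the wave packets of bound states of the fibers $H_C(P)$.

For a partition $a$ of $\{1,\dots,N\}$ into clusters, put $H_a=\sum_{C\in a}H_C=T-U_a$ and $\ch_a^{\rm b}=\bigotimes_{C\in a}\ch_C^{\rm b}$. The partition with one cluster is called $a_{\max}$. For the full system we drop the index $C$.

\subsection{Main results}

\begin{theorem}\label{main}
Let $d,N\geq2$, $\alpha_1\in(1,2)$, and $\lambda\in(0,1)$. There is $\tau\in(0,1/2]$, depending only on these four numbers, such that the following holds whenever $\alpha\in[\alpha_1,2)$ and
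\begin{equation}\label{eq:hyp}
\theta\leq\lambda\,\frac{\alpha(\alpha-1)}2\,\tau^{2-\alpha}.
\end{equation}
\begin{enumerate}
\item For every partition $a$, the wave operators $W_a^\pm=\slim_{t\to\pm\infty}\me{itH}\me{-itH_a}$ exist on $\ch_a^{\rm b}$.
\item They are asymptotically complete, that is,
$$\ch=\bigoplus_a\ran W_a^+=\bigoplus_a\ran W_a^- .$$
\item For $P\neq0$, the operator $H(P)$ has no singular continuous spectrum.
\end{enumerate}
\end{theorem}

The right side of \eqref{eq:hyp} is positive and tends to $\lambda$ as $\alpha\to2$. This has the following consequence.

\begin{corollary}
Fix $d,N\geq2$.
\begin{enumerate}
\item For each $\alpha\in(1,2)$ there is $\kappa_0>0$ such that the conclusions of Theorem~\ref{main} hold for all $\kappa_{jl}\in(-\infty,\kappa_0]$.
\item For each $\theta_1<1$ there is $\alpha_0<2$ such that they hold for all $\alpha\in(\alpha_0,2)$ and all couplings with $\theta\leq\theta_1$.
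\end{enumerate}
\end{corollary}

If all couplings are equal, the statements restrict to bosons and to fermions. Condition \eqref{eq:hyp} does not reduce the problem to a single channel, as the next result shows.

\begin{proposition}\label{pairs}
If $C=\{j,l\}$ and $\kappa_{jl}>0$, then $H_C(P)$ has infinitely many discrete eigenvalues for every $P\neq0$.
\end{proposition}

Theorem~\ref{main} assumes nothing about embedded eigenvalues, threshold eigenvalues, resonances, or the decay of eigenfunctions.

\subsection{Used frameworks and new tools}

The architecture of the proof is classical. We use Deift--Simon wave operators \cite{DS}, propagation observables of Graf's type \cite{Gr}, and Yafaev's smoothed maxima \cite{Ya}. The observation that clusters of small internal energy spread slowly is due to Enss \cite{En}. We refer to \cite{DG} for these methods.

The constructions of Graf and Yafaev rest on the free motion of the center of mass of an isolated cluster. This fails for $\alpha<2$. Three tools take its place.
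\begin{enumerate}
\item[(a)] The generators of dilations and rotations of a cluster combine into an operator $X_C$ with $i[H_C,X_C]=V_C$, whatever the internal state is (Lemma~\ref{centers}). This is reminiscent of the relativistic center of energy.
\item[(b)] When all particles have nearly the same velocity, we apply a convex function to the noncommuting operators $X_C-X_{C^c}$. The resulting propagation estimate has integrable errors and needs no information on thresholds (Proposition~\ref{split}).
\item[(c)] A virial identity involving the energy density shows that a state whose diameter is $o(t)$ is bound (Proposition~\ref{bound}). It replaces the Mourre estimate.
\end{enumerate}

\subsection{Discussion and comparison with earlier results}

For $\alpha=2$, asymptotic completeness with short-range pair potentials is due to Sigal and Soffer \cite{SS}. Other proofs were given in \cite{Gr,Ya}, and long-range potentials were treated in \cite{De93}. The earlier results of Iorio and O'Carroll \cite{IO} for weak potentials and of Lavine \cite{La} for repulsive ones concern systems without bound clusters. By Proposition~\ref{pairs}, such arguments cannot cover attractive Hardy potentials.

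For dispersive $N$-body operators, Mourre estimates were obtained under additional hypotheses by Derezi\'nski \cite{De90} and G\'erard \cite{Ge}. Completeness is known for charge transfer models \cite{Zi} and for certain three-particle systems in magnetic fields \cite{GL}. Breeling and Soffer \cite{BS} treat negative energies of a three-body system with one massless particle, under spectral assumptions on a subsystem. Apart from exactly solvable models, we know of no published completeness theorem for arbitrarily many particles with non-quadratic dispersion and moving bound clusters.

\subsection{Outlook}

We do not settle the whole problem raised in \cite{IM}. For fixed $\alpha$, attractive couplings between the bound \eqref{eq:hyp} and $\theta=1$ remain open, and we have not computed $\tau$. Nor do we treat $\alpha\leq1$, the larger range of couplings admissible for fermions, or additional potentials that break the scaling symmetry.

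The following heuristic, which is not used below, suggests that strong attraction needs a further idea. If a bound cluster is heavier than a threshold of a larger one, then the conservation laws allow the larger one to emit a particle backwards. Classically, such emissions can recur forever along a line.

\subsection{Organization}

Section~\ref{s:prep} sets up a calculus of asymptotically commuting observables. Section~\ref{s:prop} shows that part of every state either breaks up or has nearly equal particle velocities. The second case is analyzed in Sections~\ref{s:comoving} and~\ref{s:bound}. Theorem~\ref{main} is proved in Section~\ref{s:proof}, and Proposition~\ref{pairs} in the appendix.

\section{Preparations for propagation estimates}\label{s:prep}

We assume \eqref{eq:hyp} throughout. A constant is \emph{uniform} if it depends only on $d,N,\alpha_1,\lambda$, and $\lesssim$ refers to uniform constants. Constants in $O(\cdot)$ may depend on all fixed data. We shall require $\tau$ to lie below finitely many uniform constants. Since $H_a$ also satisfies \eqref{eq:hyp}, everything proved for $H$ applies to $H_a$, with the same uniform constants. The norm of a tuple of operators is the Euclidean norm of the norms of its entries.

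\subsection{Low energy in a moving frame}

Let $v_j=\alpha|p_j|^{\alpha-2}p_j$. For $k\in\R^{dN}$ we always write $w_j=\alpha|k_j|^{\alpha-2}k_j$. The inverse map $w\mapsto k(w)$ is continuous and is the gradient of $w\mapsto(\alpha-1)\sum_j|k_j|^\alpha$. Put
$$
D_k=T-w\cdot p+(\alpha-1)\sum_j|k_j|^\alpha,\qquad S_k=\alpha^{-1}(v-w)\cdot(p-k).
$$
Convexity gives $D_k\leq\alpha S_k$. The Hessian of $|\xi|^\alpha$ is at least $\alpha(\alpha-1)|\xi|^{\alpha-2}$, so by Taylor's formula
\begin{equation}\label{eq:taylor}
D_k,\,S_k\geq\frac{\alpha(\alpha-1)}2\sum_j|p_j-k_j|^2\big(|k_j|+|p_j-k_j|\big)^{\alpha-2}.
\end{equation}
As $T\lesssim H$, there is a uniform $r_0$ with $\|\one(H\leq3)\,v\,\one(H\leq3)\|\leq r_0/2$. From now on we only consider $k$ with $|w_j|\leq2r_0$ for all $j$. In particular, $|k|\lesssim1$.

\begin{lemma}\label{weak}
There is a uniform $c_1$ such that $U_a\leq\lambda D_k+c_1\tau$ and $U_a\leq\lambda S_k+c_1\tau$. The same holds for every subsystem.
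\end{lemma}

\begin{proof}
Conjugating \eqref{eq:theta} with $\me{ik\cdot x}$ gives $U_a\leq\theta\sum_j|p_j-k_j|^\alpha$. If $|p_j-k_j|\geq\tau(|k_j|+|p_j-k_j|)$, then by \eqref{eq:hyp} the $j$-th term is at most $\lambda$ times the $j$-th term in \eqref{eq:taylor}. Otherwise $|p_j-k_j|\leq2\tau|k_j|$.
\end{proof}

If $k_j=k_C$ for all $j\in C$ and all $C\in a$, we set
$$
K_{a,k}=D_k-U_a=\sum_{C\in a}\big(H_C-w_C\cdot P_C+(\alpha-1)|C||k_C|^\alpha\big).
$$
This is a function of the commuting operators $P_C,H_C$, $C\in a$, and $K_{a,0}=H_a$. We take $\tau$ so small that $K_{a,k}\geq-1$.

\begin{lemma}\label{low}
For $r\in(0,1]$ there is a uniform $\delta(r)\in(0,r]$, nondecreasing in $r$, with the following property. If $\tau\leq\delta(r)$ and $E=\one(K_{a,k}\leq\delta(r))$, then
$$\|E(p-k)E\|\leq r,\qquad\|E(v-w)E\|\leq r .$$
Moreover, on $\ran E$ we have $\big|P_C-|C|k_C\big|+\big|H_C-|C||k_C|^\alpha\big|\lesssim r$ for $C\in a$.
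\end{lemma}

\begin{proof}
Lemma~\ref{weak} gives $ED_kE\lesssim\delta(r)$. By \eqref{eq:taylor}, for each $\rho>0$ there is a uniform $c_\rho$ with $|p-k|+|v-w|\leq\rho+c_\rho D_k$. This proves the first two bounds. The bound on $P_C$ follows because $P_C$ commutes with $E$. Each summand of $K_{a,k}$ is at least $-c_1\tau$, so its modulus on $\ran E$ is $\lesssim r$. This gives the bound on $H_C$.
\end{proof}

\subsection{Locality}

Let $\mathcal F$ be the algebra of Fourier transforms of finite complex measures on $\R^{dN}$ with finite moments of all orders. It contains the constants, $C_c^\infty(\R^{dN})$, and the functions $\phi(x_j-x_l)$ with $\phi\in C_c^\infty(\R^d)$. We write $\chi_R=\chi(x/R)$ for $R\geq1$. Let $|x|_a$ be the smallest distance between particles in different clusters of $a$, with $|x|_{a_{\max}}=\infty$.

Below, $K,K'$ stand for operators of the form $K_{a,k}$, and $g,g',\phi$ are smooth with compact support. Let $\mathfrak B_1$ be the algebra generated by
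$$g(K),\qquad\phi(P_C),\qquad g(K)\,Q\,g'(K'),$$
where $Q$ is $|p_j|^\alpha$, $\kappa_{jl}|x_j-x_l|^{-\alpha}$, or a component of $p_j$. Let $\mathfrak B$ be generated by $\mathfrak B_1$ and the components of $g(K)v_jg'(K')$ and $i[g(K),x_j]$. Given such an expression $b$, we obtain $b^a$ by setting to zero all couplings between different clusters of $a$.

\begin{lemma}\label{local}
Let $\chi,\chi'\in\mathcal F$ with $\chi\chi'=0$. If $b\in\mathfrak B_1$, then $[b,x]$ is bounded and
\begin{gather}
i[b,\chi_R]=R^{-1}(\nabla\chi)_R\cdot i[b,x]+O(R^{-\alpha}),\qquad\chi_Rb\chi'_R=O(R^{-\alpha}),\label{eq:L1}\\
\one(|x|_a\geq R)(b-b^a)=O(R^{-\alpha}).\label{eq:L2}
\end{gather}
If $b\in\mathfrak B$, then $[b,\chi_R]$ and the left side of \eqref{eq:L2} are $O(R^{1-\alpha})$.
\end{lemma}

\begin{proof}
Let $b$ act between two of the spaces $\cq,\ch,\cq^*$, and put $b(\xi)=\me{-i\xi\cdot x}b\,\me{i\xi\cdot x}$. We say that $b$ has \emph{order} $\alpha$ if, for some $n$,
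$$b(\xi)=b+\xi\cdot i[b,x]+O(|\xi|^\alpha\langle\xi\rangle^n)$$
with $[b,x]$ bounded. We say that it has order $\alpha-1$ if $b(\xi)=b+O(|\xi|^{\alpha-1}\langle\xi\rangle^n)$. Both properties are preserved under products.

The gradient of $|\xi|^\alpha$ is H\"older continuous with exponent $\alpha-1$, and potentials commute with $x$. Hence $K$ and $Q$ have order $\alpha$ as maps $\cq\to\cq^*$, and $v_j$ has order $\alpha-1$. By the resolvent identity, $(z-K)^{-1}:\cq^*\to\cq$ has order $\alpha$, with constants that are polynomial in $|\operatorname{Im}z|^{-1}$ for bounded $z$. By the Helffer--Sj\"ostrand formula, $g(K):\cq^*\to\cq$ has order $\alpha$, and $i[g(K),x]$ has order $\alpha-1$. Inserting $\chi_R=\int\me{i\xi\cdot x/R}d\mu(\xi)$ gives the commutator estimates in the respective norms. Since $\chi\nabla\chi'=0$, we also get $\chi_Rb\chi'_R=O(R^{-s})$ for $b$ of order $s$.

We next show that $\chi_R(b-b^a)=O(R^{-s})$ whenever $\chi\in\mathcal F$ is supported in some set $\{|x|_a\geq\epsilon\}$. This is clear for $b=K$ and $b=Q$. Choose $\tilde\chi\in\mathcal F$ equal to one on $\supp\chi$ and supported in $\{|x|_a\geq\epsilon/2\}$; a product of pair cutoffs will do. The identity
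\begin{multline*}
\chi_R(b_1b_2-b_1^ab_2^a)=\chi_R(b_1-b_1^a)b_2+\chi_Rb_1^a\tilde\chi_R(b_2-b_2^a)\\
+\chi_Rb_1^a(1-\tilde\chi_R)(b_2-b_2^a)
\end{multline*}
shows that the property passes to products. The same splitting, applied in the resolvent identity, shows that it passes to resolvents. It therefore holds for $g(K)$ and $i[g(K),x]$.
\end{proof}

The following elementary identity, familiar from the Lov\'asz extension, rewrites weighted sums over particles as sums over clusters. For real $z_j$, $j\in C$, and with $b_B=\sum_{j\in B}b_j$,
\begin{equation}\label{eq:lovasz}
\sum_{j\in C}z_jb_j=\big(\min_Cz\big)b_C+\sum_{\emptyset\neq B\subsetneq C}\gamma_B(z)\,b_B,\qquad\gamma_B(z)=\big(\min_Bz-\max_{C\setminus B}z\big)_+ .
\end{equation}
To check it, order the $z_j$ and sum by parts.

\subsection{Asymptotically commuting observables}

We now consider uniformly bounded families of operators indexed by $t\geq1$, and we put $y=x/t$. We write $A\equiv B$ if $A-B=O(t^{-\epsilon})$ for some $\epsilon>0$. For selfadjoint families we write $A\succeq B$ if $A\geq B-O(t^{-\epsilon})$. We say that $A$ and $B$ \emph{almost commute} if $[A,B]\equiv0$.

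Let $\phi$ be Lipschitz with compact support. Then $\phi(y)$ almost commutes with every $b\in\mathfrak B$. To see this, mollify $\phi$ on a scale $t^{-\epsilon}$ and use the proof of Lemma~\ref{local}. Splitting at $|y|_a=t^{-1/2}$ shows moreover that
\begin{equation}\label{eq:delete}
\phi(y)b\equiv\phi(y)b^a\qquad\text{if }|\phi(y)|=O(|y|_a).
\end{equation}

An element of $\mathfrak B$ is called an \emph{$a$-function} if it is built only from $K_{a,k}$ and $P_C,H_C$ with $C\in a$. Let $\mathfrak Z$ be the algebra generated by the following families: those that are $\equiv0$, the $a_{\max}$-functions, the $\phi(y)$, and the products $\phi(y)c$, where $c$ is an $a$-function and $|\phi(y)|=O(|y|_a)$.

\begin{lemma}
Any two elements of $\mathfrak Z$ almost commute.
\end{lemma}

\begin{proof}
Let $\phi c$ and $\phi'c'$ belong to partitions $a$ and $a'$ with common refinement $a''$. Then $|\phi\phi'|=O(|y|_{a''})$, and \eqref{eq:delete} gives
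$$[\phi c,\phi'c']\equiv\phi\phi'[c,c']\equiv\phi\phi'[c^{a''},c'^{\,a''}]=0 .$$
The other cases are simpler.
\end{proof}

Fix $E_0$ such that $K_{a,k}\leq3$ implies $H_a\leq E_0$, for all $a$ and $k$. Fix a real $h\in C_c^\infty(\R)$ with $h(s)=s$ on $[-1,E_0+1]$, and put
$$\tilde H=h(H),\qquad\tilde v=i[\tilde H,x],\qquad\DD=t\big(\partial_t+i[\tilde H,\cdot\,]\big).$$
We define $\tilde H_a$ and $\DD_a$ likewise. By \eqref{eq:L1},
\begin{equation}\label{eq:Dchi}
\DD\chi(y)\equiv\nabla\chi(y)\cdot(\tilde v-y),\qquad\chi\in C_c^\infty .
\end{equation}
If $g$ is supported below $3$ and $K=K_{a_{\max},k}$, then $g(K)\tilde vg(K)=g(K)vg(K)$.

We use the Weyl functional calculus, cf.~\cite{An}. For bounded selfadjoint $u=(u_1,\dots,u_n)$, bounded $G$, and $q(z)=\int\hat q(\xi)\me{i\xi\cdot z}d\xi$ in $C_c^\infty(\R^n)$, let
$$q[u;G]=\int\hat q(\xi)\int_0^1\me{is\xi\cdot u}\,G\,\me{i(1-s)\xi\cdot u}\,ds\,d\xi,\qquad q(u)=q[u;1].$$

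\begin{lemma}\label{weyl}
\begin{enumerate}
\item If $q$ vanishes near the box $\prod_\mu[-\|u_\mu\|,\|u_\mu\|]$, then $q[u;G]=0$. In particular, the definition extends to all $q\in C^\infty(\R^n)$.
\item For norm-$C^1$ families, $\DD q(u)=\sum_\mu(\partial_\mu q)[u;\DD u_\mu]$.
\item If $u_\mu,G\in\mathfrak Z$, then $q(u)$ almost commutes with $\mathfrak Z$, and
$$q[u;G]\equiv q(u)G,\qquad q(u)q'(u)\equiv(qq')(u).$$
If in addition $q\geq0$, then $q(u)\succeq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For complex $\xi$ we have $\|\me{i\xi\cdot u}\|\leq\exp\sum_\mu|\operatorname{Im}\xi_\mu|\,\|u_\mu\|$, so (1) follows from the Paley--Wiener--Schwartz theorem. Item (2) is Duhamel's formula. Duhamel's formula also gives the equivalences in (3), with errors $O(t^{-\epsilon})$ times a fixed $C^{n'}$-norm of the functions involved. For the last claim, apply multiplicativity to $q_t=(q+t^{-\epsilon'})^{1/2}$. The $C^{n'}$-norm of $q_t$ on a fixed box is $O(t^{n'\epsilon'})$, so it suffices to take $\epsilon'$ small.
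\end{proof}

We enlarge $\mathfrak Z$ so that it contains the families $q(u)$ from Item (3).

\section{Propagation estimates}\label{s:prop}

\subsection{Maximal velocity estimates}

Fix a smooth nonincreasing $F$ with $F=1$ on $(-\infty,1]$ and $F=0$ on $[2,\infty)$, such that $\beta=\sqrt{-F'}$ is smooth. Put $F_r=F(|y-w|/r)$ and $\beta_r=\beta(|y-w|/r)$.

\begin{lemma}\label{maxvel}
Let $0<\delta\leq3$, and suppose that $E=\one(K_{a,k}\leq\delta)$ satisfies $\|E(v-w)E\|\leq r/2$. Let $g=g(K_{a,k})$, where $g$ is real and supported below $\delta$, and let $\Pi=gF_rg$. Then
\begin{equation}\label{eq:maxvel}
\DD_a\Pi\succeq\tfrac12\,g\beta_r^2g .
\end{equation}
If $a=a_{\max}$ and $\psi=g\psi$, then $(1-F_r)\me{-itH}\psi\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $n=(y-w)/|y-w|$. Let $g'$ be a further cutoff with values in $[0,1]$, supported below $\delta$, with $g'g=g$. By \eqref{eq:Dchi},
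$$\DD_a\Pi\equiv r^{-1}g\beta_r\big(|y-w|-\re\,n\cdot g'(v-w)g'\big)\beta_rg .$$
Since $|y-w|\geq r$ on $\supp\beta_r$, this gives \eqref{eq:maxvel}.

For the second claim, let $w_*$ be the common value of the $w_j$, and consider the solution $\psi'_t=\me{-i(t-t_0)\tilde H}\me{-it_0w_*\cdot P}\psi$. By \eqref{eq:maxvel},
$$\langle\psi'_t,F_r\psi'_t\rangle\geq\langle\psi,F(|x|/(rt_0))\psi\rangle-O(t_0^{-\epsilon}),\qquad t\geq t_0 .$$
For fixed $t_0$, the commutator of $F_r$ with $\me{it_0(\tilde H-w_*\cdot P)}$ tends to zero. Now let $t\to\infty$ and then $t_0\to\infty$.
\end{proof}

\subsection{Deift--Simon wave operators}

A family of vectors $\phi_t$ is called \emph{$H$-asymptotic} if $\me{itH}\phi_t$ converges as $t\to\infty$. Let $\ch_{\rm scat}$ be the closed span of all limits $\lim_{t\to\infty}\me{itH}\me{-itH_a}\phi$ that exist, where $a\neq a_{\max}$ and $\phi\in\ch$. This space is invariant under $\me{isH}$, translations, and dilations. We write $\ch_1(H)=\ran\one_{[1,2]}(H)$.

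\begin{definition}
Let $a\neq a_{\max}$. A selfadjoint norm-$C^1$ family $J\in\mathfrak Z$ is an \emph{$a$-detector} if it has the following two properties.
\begin{enumerate}
\item[(i)] $J\,\one(|y|_a\leq\epsilon)=O(t^{-\alpha})$ for some $\epsilon>0$.
\item[(ii)] There is a family $Y\geq0$ with $\pm\DD J\leq Y$ such that
\begin{equation}\label{eq:smooth}
\int_1^\infty\langle\phi_t,Y\phi_t\rangle\,\frac{dt}t=O(\|\phi\|^2)
\end{equation}
for all $\phi\in\ch$, both for $\phi_t=\me{-it\tilde H}\phi$ and for $\phi_t=\me{-it\tilde H_a}\phi$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{transfer}
Let $J$ be an $a$-detector.
\begin{enumerate}
\item If $\psi\in\ch_1(H)$ and $\psi\perp\ch_{\rm scat}$, then $J\me{-itH}\psi\to0$.
\item If $\phi\in\ch_1(H_a)$, then $J\me{-itH_a}\phi$ is $H$-asymptotic.
\end{enumerate}
\end{lemma}

\begin{proof}
By (i) and \eqref{eq:L2}, we have $J(f(H)-f(H_a))=O(t^{-\alpha})$ for $f\in C_c^\infty$. Let $L,L'\in\{\tilde H,\tilde H_a\}$. Then the derivative of $\me{itL}J\me{-itL'}$ equals $t^{-1}\me{itL}(\DD J)\me{-itL'}+O(t^{-\alpha})$. Since
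$$|\langle\phi,(\DD J)\psi\rangle|\leq\langle\phi,Y\phi\rangle^{1/2}\langle\psi,Y\psi\rangle^{1/2},$$
estimate \eqref{eq:smooth} and the Cauchy--Schwarz inequality show that all four strong limits exist. As $J$ almost commutes with $f(H)$, the limits intertwine the respective Hamiltonians. They therefore respect the spaces $\ch_1$, on which the tildes may be dropped. This proves (2).

It also shows that $J\me{-itH}\psi$ is both $H$- and $H_a$-asymptotic for every $\psi\in\ch_1(H)$. Thus the selfadjoint operator $\slim\me{itH}J\me{-itH}$ on $\ch_1(H)$ has its range in $\ch_{\rm scat}$. This proves (1).
\end{proof}

\subsection{Localization near classical trajectories}

Let $r_*\in(0,1/2]$ be a small uniform number, to be fixed in Sections~\ref{s:comoving} and~\ref{s:bound}, and let $\delta_*=\delta(r_*)$. With a small uniform $c_2>0$, define
$$r_1=1,\qquad\delta_i=\min\{\delta_*,\delta(r_i/2)\},\qquad r_{i+1}=c_2\delta_i,\qquad1\leq i\leq N^2 .$$
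We assume $\tau\leq\delta_{N^2}$. A \emph{cell} is a triple $(a,k,i)$ such that $k$ is constant on the clusters of $a$, and $|w_j-w_l|\geq8r_i$ whenever $j$ and $l$ lie in different clusters. The \emph{observable of the cell} is
$$\Pi=g(K_{a,k})F_{r_i}g(K_{a,k}),$$
where $g$ is real, equals one on $[-1,\delta_i/2]$, and is supported below $\delta_i$.

If $a\neq a_{\max}$, then $\Pi$ is an $a$-detector. Indeed, (i) follows from \eqref{eq:L1}. Consequently $\DD\Pi\equiv\DD_a\Pi$, and this is $\succeq0$ by Lemmas~\ref{low} and~\ref{maxvel}. So (ii) holds with $Y=\DD\Pi+ct^{-\epsilon}$ for suitable $c,\epsilon>0$, by integration in $t$.

\begin{proposition}\label{cells}
If $c_2$ and then $\tau$ are small enough, the following holds. For every nonzero $\psi\in\ch_1(H)$ there are a cell $(a,k,i)$ and a function $\chi\in C_c^\infty(\{|y-w|<r_i/2\})$ such that
$$\limsup_{t\to\infty}\|\one(K_{a,k}\leq\delta_i/4)\,\chi(y)\,\me{-itH}\psi\|>0 .$$
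\end{proposition}

\begin{proof}
Let $\|\psi\|=1$ and $\psi_t=\me{-itH}\psi$. Let $f=f(H)$, where $0\leq f\leq1$ equals one on $[1,2]$ and is supported below $3$.

\smallskip\noindent\textbf{Step 1: A limit measure.}
By mollification there is a real $\Phi\in C_c^\infty$ with $|\nabla\Phi(y)-k(y)|\leq\tau$ for $|y|\leq2r_0$. Since $\langle\psi_t,\Phi(y)\psi_t\rangle$ is bounded, its derivative with respect to $\ln t$ tends to zero along some sequence $t_n\to\infty$.

Let $\mathcal V$ be the real span of $1,T,U$ and the components of $p$ and $v$. After passing to a subsequence, the limits
$$\mu_Q(\chi)=\lim_n\langle\psi_{t_n},\chi(x/t_n)\,fQf\,\psi_{t_n}\rangle,\qquad Q\in\mathcal V,\ \chi\in C_c^\infty,$$
exist. By Lemma~\ref{maxvel} with $k=0$ and $r=r_0$, $\mu=\mu_1$ is a probability measure on $\{|y|\leq2r_0\}$. Since $\chi(y)$ almost commutes with $fQf$, each $\mu_Q$ is a real measure with $|\mu_Q|\leq\|fQf\|\mu$, and $\mu_Q\geq0$ if $Q\geq0$. Hence, for $\mu$-almost every $y$, the densities $\langle Q\rangle_y=d\mu_Q/d\mu$ define a positive normalized functional on $\mathcal V$. We have $|\langle p\rangle_y|+|\langle v\rangle_y|\lesssim1$.

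\smallskip\noindent\textbf{Step 2: Two virial identities.}
By \eqref{eq:Dchi} and the choice of $t_n$,
$$\Big|\int k(y)\cdot(\langle v\rangle_y-y)\,d\mu\Big|\lesssim\tau .$$
Let $A=\re\,x\cdot p$. Scaling gives $i[\tilde H,fAf]=\alpha Hf^2$ on $\mathcal D(\langle x\rangle)$, and $fAf-x\cdot fpf$ is bounded. Hence $\chi(y)(y\cdot fpf-\alpha Hf^2)\me{-it\tilde H}$ tends strongly to zero on $\mathcal D(\langle x\rangle)$, and then on $\ch$. This shows $\alpha\langle H\rangle_y=y\cdot\langle p\rangle_y$ almost everywhere. Now
$$\alpha(S_{k(y)}-U)=(\alpha H-y\cdot p)-k(y)\cdot(v-y).$$
Therefore $\langle S_{k(y)}-U\rangle_y\lesssim\tau$ on a set of positive measure. On this set, Lemma~\ref{weak} gives $\langle S_{k(y)}\rangle_y\lesssim\tau$. Using $D_k\leq2S_k$, we obtain
\begin{equation}\label{eq:radial}
\langle D_{k(y)}-U\rangle_y\lesssim\tau\qquad\text{on a set of positive $\mu$-measure.}
\end{equation}

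\smallskip\noindent\textbf{Step 3: Covering by cells.}
Let $|y|\leq2r_0$. For small $c_2$, each distance $|y_j-y_l|$ lies in at most two of the $N^2$ intervals $(r_{i+1},8r_i)$. So one of these intervals contains no such distance. For this $i$, the relation $|y_j-y_l|\leq r_{i+1}$ defines a partition $a$. Replacing all $y_j$ in a cluster by one of them gives a vector $w$ such that $(a,k(w),i)$ is a cell and $|y-w|\leq\sqrt Nr_{i+1}$. Thus finitely many balls $\{|y-w|<2\sqrt Nr_{i+1}\}$ belonging to cells cover $\supp\mu$. For small $c_2$, their radii are at most $r_i/2$.

Suppose the proposition fails, and let $\chi$ be real and supported in one of these balls. By \eqref{eq:delete},
$$\mu_{D_k-U}(\chi^2)=\lim_n\langle\chi\psi_{t_n},f(H_a)K_{a,k}f(H_a)\chi\psi_{t_n}\rangle\geq\tfrac14\delta_i\,\mu(\chi^2).$$
So $\langle D_k-U\rangle_y\geq\delta_i/4$ almost everywhere in the ball. The map $w\mapsto\langle D_{k(w)}-U\rangle_y$ has a uniform Lipschitz constant. For small $c_2$ it follows that $\langle D_{k(y)}-U\rangle_y\geq\delta_{N^2}/8$ almost everywhere. This contradicts \eqref{eq:radial} if $\tau$ is small.
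\end{proof}

\section{Particles with nearly equal velocities}\label{s:comoving}

In this section and the next, we fix $k=(k_*,\dots,k_*)$ with $|k_*|\geq1/(2N)$. We write $w=(w_*,\dots,w_*)$, $K_a=K_{a,k}$, and $K=K_{a_{\max}}$. We fix cutoffs $g_1,g_2,g_3\in C_c^\infty((-\infty,\delta_*);[0,1])$ with $g_1=1$ on $[-1,\delta_*/2]$, $g_1g_2=g_1$, and $g_2g_3=g_2$. By Lemma~\ref{low}, for small $r_*$ and $C\in a$,
\begin{equation}\label{eq:near}
\big|P_C-|C|k_*\big|+\big|H_C-|C||k_*|^\alpha\big|+|V_C-w_*|\lesssim r_*\qquad\text{where }K_a\leq\delta_* .
\end{equation}

\subsection{The center of a cluster}

\begin{lemma}\label{centers}
Let $C\in a$, let $e\in\R^d$ be a unit vector, and let $g=g_3(K_a)$. There is a symmetric operator $X^a_{C,e}=\sum_{j\in C}x_j\cdot b_j+b_0$ on $\mathcal D(\langle x\rangle)$, with $b_0$ bounded and $b_j\in\mathfrak B_1$, such that
$$i[\tilde H_a,X^a_{C,e}]=g^2\,e\cdot V_C,\qquad\sum_{j\in C}b_j=g^2e,\qquad\Big\|b_j-\frac{g^2e}{|C|}\Big\|\lesssim r_* .$$
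Here $b_j=\Xi(P_C)\,gp_jg$ with a matrix-valued function $\Xi\in C_c^\infty$.
\end{lemma}

\begin{proof}
For $P$ near $|C|k_*$, define
$$\Xi(P)z=|P|^{-2}\big((e\cdot P)z+(P\cdot z)e-(e\cdot z)P\big),\qquad z\in\R^d,$$
and cut off smoothly outside the range of $P_C$ allowed by \eqref{eq:near}. This matrix lies in $\R I+\mathfrak{so}(d)$. On that range it satisfies $\Xi(P)P=e$ and $d^{-1}\tr\Xi(P)=e\cdot P/|P|^2$. Write $\Xi(P)=\sum_\iota\xi_\iota(P)\Xi_\iota$ in a basis of $\R I+\mathfrak{so}(d)$, and put
$$A_\iota=\re\sum_{j\in C}x_j\cdot\Xi_\iota p_j,\qquad X^a_{C,e}=\re\sum_\iota g\,\xi_\iota(P_C)\,A_\iota\,g .$$
The operator $g$ maps $\mathcal D(\langle x\rangle)$ into $\{\phi\in\cq:x\phi\in\cq\}$, and $A_\iota$ maps this space into $\cq^*$. So the definition makes sense. Commuting $x_j$ to the left produces bounded errors and gives the stated form of $X^a_{C,e}$. The two properties of $b_j$ follow from $\Xi(P)P=e$, Lemma~\ref{low}, and \eqref{eq:near}.

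The group $\me{isA_\iota}$ rotates and dilates the cluster $C$. Hence
$$\me{-isA_\iota}H_a\me{isA_\iota}=H_a+\big(\me{\alpha s\tr\Xi_\iota/d}-1\big)H_C .$$
Applying $h$ and differentiating at $s=0$ gives $i[\tilde H_a,A_\iota]=\alpha d^{-1}(\tr\Xi_\iota)H_Ch'(H_a)$. Since $g$ and $P_C$ commute with $H_a$, and $gh'(H_a)=g$, the commutator formula follows.
\end{proof}

\subsection{The best splitting is separated}

Let $I$ be the finite set of pairs $\nu=(C,e)$, where $C$ is a proper cluster and $\pm e$ is a standard basis vector. Put $a(\nu)=\{C,C^c\}$ and $\varphi(n)=\sqrt{n(N-n)/N}$. With $\bar y_C$ denoting the mean of the $y_j$ over $C$, let
$$\ell_\nu(y)=\varphi(|C|)\,e\cdot(\bar y_C-\bar y_{C^c}),\qquad\fm(y)=\max_{\nu\in I}\ell_\nu(y).$$
Then $\fm$ is a norm on the relative coordinates. The next lemma is a form of a known property of optimal $2$-means clusterings, cf.~\cite{TV}.

\begin{lemma}\label{geom}
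There is $\gamma=\gamma(d,N)\in(0,1)$ such that $\ell_\nu(y)\geq(1-\gamma)\fm(y)$ implies $|y|_{a(\nu)}\geq\gamma\fm(y)$.
\end{lemma}

\begin{proof}
By homogeneity and compactness, it suffices to rule out that $\ell_\nu(y)=\fm(y)=1$ while $y_j=y_l$ for some $j\in C$, $l\notin C$. Let $z_i=e\cdot(y_i-\bar y)$, where $\bar y$ is the mean over all particles. Then $\ell_{(B,e)}(y)=\sum_{i\in B}z_i/\varphi(|B|)$. So $\sum_Bz_i\leq\varphi(|B|)$ for all subsets $B$, with equality for $B=C$. Adding the inequalities for $C\setminus\{j\}$ and $C\cup\{l\}$ gives $2\varphi(|C|)\leq\varphi(|C|-1)+\varphi(|C|+1)$. This contradicts the strict concavity of $\varphi$.
\end{proof}

Fix $s>0$ and let $\eta=\gamma s/100$. For $\nu=(C,e)$ and $a=a(\nu)$, choose $\chi_\nu\in C_c^\infty(\{|y|_a>0\};[0,1])$ equal to one on $\{|y-w|\leq3,\ |y|_a\geq\gamma s/4\}$. Define the bounded selfadjoint families
\begin{align*}
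u_\nu&=t^{-1}\varphi(|C|)\,\chi_\nu(y)\big(X^a_{C,e}-X^a_{C^c,e}\big)\chi_\nu(y),\\
\sigma_\nu&=\varphi(|C|)\,\chi_\nu(y)\,g_3(K_a)^2\,e\cdot(V_C-V_{C^c})\,\chi_\nu(y).
\end{align*}
We record three properties.

First, $u_\nu,\sigma_\nu\in\mathfrak Z$. This is clear for $\sigma_\nu$. Up to $\equiv$, the family $u_\nu$ is a sum of products of entries of $\chi_\nu\Xi(P_C)$ with expressions $\chi_\nu\sum_{j\in C}y_j^m\,g_3(K_a)p_j^ng_3(K_a)$, and likewise for $C^c$. Here $m,n$ label Cartesian components. By \eqref{eq:lovasz}, such an expression is a sum of terms $\chi_\nu\gamma_B\,g_3(K_a)P_B^ng_3(K_a)$ and one term containing $P_C^n$, which lies in $\mathfrak Z$. For $a'=\{B,C\setminus B,C^c\}$ we have $\chi_\nu\gamma_B=O(|y|_{a'})$. So \eqref{eq:delete} allows us to replace $K_a$ by $K_{a'}$, and these terms lie in $\mathfrak Z$ too.

Second, Lemma~\ref{centers} and \eqref{eq:delete} give
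\begin{equation}\label{eq:uclose}
u_\nu\equiv\chi_\nu^2\,g_3(K)^2\,\ell_\nu(y)+\chi_\nu^2\sum_j(y_j-\bar y)\cdot b'_{\nu j},\qquad\|b'_{\nu j}\|\lesssim r_* .
\end{equation}
We could subtract $\bar y$ here because $\sum_jb'_{\nu j}=0$. We choose $r_*$ so small that
$$\sum_j|y_j-\bar y|\,\|b'_{\nu j}\|\leq\gamma\fm(y)/8 .$$
This choice does not depend on $s$.

Third, we have $(\tilde H-\tilde H_a)\chi_\nu=O(t^{-\alpha})$. Hence Lemma~\ref{centers} and \eqref{eq:Dchi} give
\begin{equation}\label{eq:Du}
\DD u_\nu\equiv\sigma_\nu-u_\nu+G_\nu,\qquad\DD\sigma_\nu\equiv G'_\nu .
\end{equation}
The families $G_\nu$ and $G'_\nu$ are sums of terms $\partial\chi_\nu(y)\phi(y)b$, with $\phi$ smooth and $b\in\mathfrak B$.

Let $I_0=I\cup\{0\}$. For $z\in\R^I$ we put $z_0=s$, and we define
$$\mathcal U_\nu=\big\{z\in\R^I:\ z_\nu\geq\max_{\mu\in I_0}z_\mu-2\eta\big\},\qquad\nu\in I_0 .$$

\begin{lemma}\label{support}
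Let $\nu\in I_0$, and let $q$ be smooth with $\supp q\subset\mathcal U_\nu$. Let $\phi$ be smooth and supported in $\{|y-w|\leq2\}$. Assume that on $\supp\phi$ we have $|y|_{a(\nu)}<\gamma s/2$ if $\nu\in I$, and $\fm(y)>2s$ if $\nu=0$. Then
$$\phi(y)\,g_1(K)\,q[u;G]\,g_1(K)\equiv0$$
for every family $G$ that almost commutes with all $C_c^\infty$-functions of $y$.
\end{lemma}

\begin{proof}
Using a partition of unity, we may assume that $\phi$ is supported in a small ball around a point $y^*\in\supp\phi$. Let $\phi'$ equal one near $\supp\phi$, with values in $[0,1]$ and support in the doubled ball. Put $\fm=\fm(y^*)$ and
$$z^*_\mu=\chi_\mu(y^*)^2\ell_\mu(y^*),\qquad Z_\mu=g_2(K)\phi'\,(u_\mu-z_\mu^*)\,\phi'g_2(K).$$
By \eqref{eq:uclose}, $\|Z_\mu\|\leq\gamma\fm/8+\eta$ for large $t$, provided the ball is small.

If $\phi'=1$ on $\supp\phi''$, then $\phi''g_1(K)(u_\mu-z^*_\mu-Z_\mu)\equiv0$, and all these families almost commute. We may insert such a $\phi''$, equal to one on $\supp\phi$, on both sides of $G$. Duhamel's formula then replaces $u$ by $z^*+Z$ in the expression to be estimated. By Lemma~\ref{weyl}(1), it remains to show that $\mathcal U_\nu$ contains no $z$ with $|z_\mu-z^*_\mu|\leq\gamma\fm/8+\eta$ for all $\mu\in I$.

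Suppose $z$ is such a point, and let $\mu$ satisfy $\ell_\mu(y^*)=\fm$. If $\fm\geq s/2$, then Lemma~\ref{geom} gives $\chi_\mu(y^*)=1$, and so
$$z_\mu\geq\fm-\gamma\fm/8-\eta .$$
For $\nu=0$ we have $\fm>2s$, hence $z_\mu>s+2\eta$. This contradicts $z\in\mathcal U_0$.

For $\nu\in I$, the inequalities $s-2\eta\leq z_\nu\leq9\fm/8+\eta$ give $\fm\geq s/2$. Then $z_\nu\geq z_\mu-2\eta$ yields
$$z_\nu^*\geq\fm-\gamma\fm/4-4\eta\geq(1-\gamma)\fm .$$
Thus $\ell_\nu(y^*)\geq(1-\gamma)\fm$. Lemma~\ref{geom} now gives $|y^*|_{a(\nu)}\geq\gamma s/2$, contrary to the assumption.
\end{proof}

\subsection{A partition of unity into detectors}

\begin{proposition}\label{split}
For every $s>0$ there are $a(\nu)$-detectors $J_\nu$, $\nu\in I$, and a family $J_0\in\mathfrak Z$ such that
$$J_0+\sum_{\nu\in I}J_\nu\equiv F(|y-w|)^2g_1(K)^2 .$$
Moreover, $\phi(y)J_0\equiv0$ for all $\phi\in C_c^\infty(\{\fm>2s\})$.
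\end{proposition}

\begin{proof}
\textbf{Step 1: Smoothed maxima.}
For the moment we treat $z_0$ as a variable. Let $\xi_\nu$, $\nu\in I_0$, be independent random variables with a smooth density $\rho$ that is positive exactly on $(-\eta,\eta)$. Put
$$\Theta(z)=\mathbb E\max_{\mu\in I_0}(z_\mu+\xi_\mu),\qquad q_\nu(z)=\mathbb P\Big(z_\nu+\tfrac12\xi_\nu=\max_{\mu\in I_0}\big(z_\mu+\tfrac12\xi_\mu\big)\Big).$$
These functions are smooth, and $\sum_{\nu\in I_0}q_\nu=1$. The function $q_\nu$ is supported in $\mathcal U_\nu$. The derivatives $\partial_\mu\Theta$ and $\partial_\mu q_\nu$ are supported in $\mathcal U_\mu$.

The Hessian of $\Theta$ is the quadratic form $\frac12\sum_{\mu\neq\nu}c_{\mu\nu}(z)(\zeta_\mu-\zeta_\nu)^2$, where
$$c_{\mu\nu}(z)=\int\rho(r-z_\mu)\rho(r-z_\nu)\prod_{\nu'\neq\mu,\nu}\mathbb P(z_{\nu'}+\xi_{\nu'}<r)\,dr\geq0 .$$
This weight is positive if both $z_\mu$ and $z_\nu$ are at least $\max z-\eta$. The Hessian of $q_\nu$ involves only indices of this kind. It also annihilates constant vectors, since $q_\nu$ is invariant under a common shift of all variables. By compactness, on each bounded set there is $L$ with
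\begin{equation}\label{eq:dominate}
\pm\nabla^2q_\nu\leq L\,\nabla^2\Theta .
\end{equation}
From now on $z_0=s$.

\smallskip\noindent\textbf{Step 2: Heisenberg derivatives.}
Write $g=g_1(K)$, $F=F(|y-w|)$, and $\beta=\beta(|y-w|)$. For $q=\Theta$ and for $q=q_\nu$, set
\begin{align*}
\Gamma_q&=\re\,gF\Big(q(u)+\sum_{\mu\in I}(\partial_\mu q)(u)(\sigma_\mu-u_\mu)\Big)Fg,\\
Q_q&=\re\,gF\sum_{\mu,\mu'\in I}(\partial_\mu\partial_{\mu'}q)(u)\,(\sigma_\mu-u_\mu)(\sigma_{\mu'}-u_{\mu'})\,Fg .
\end{align*}
We compute $\DD\Gamma_q$ by Lemma~\ref{weyl} and \eqref{eq:Du}. A term containing $G_\mu$ or $G'_\mu$ also contains a derivative of $q$ that is supported in $\mathcal U_\mu$. On $\supp F\cap\supp\nabla\chi_\mu$ we have $|y|_{a(\mu)}\leq\gamma s/4$. So all these terms are $\equiv0$ by Lemma~\ref{support}. The terms linear in $\sigma-u$ cancel. The terms in which $F$ is differentiated carry a factor $\beta^2$. Thus
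$$\DD\Gamma_q\equiv Q_q+g\beta\,O(1)\,\beta g .$$

Put $Y_0=Q_\Theta+g\beta^2g$. Lemma~\ref{weyl}(3), applied to functions of $(u,\sigma)$, and \eqref{eq:dominate} give
\begin{equation}\label{eq:Y0}
Y_0\succeq0,\qquad L'Y_0\succeq\pm\DD\Gamma_{q_\nu}
\end{equation}
for large $L'$. Since $r_*\leq1/2$, Lemma~\ref{maxvel} applies with $r=1$. It yields
$$\DD\big(\Gamma_\Theta+L''gFg\big)\succeq Y_0$$
for large $L''$. Integration in $t$ proves \eqref{eq:smooth} for $Y_0$ along the flow of $\tilde H$.

\smallskip\noindent\textbf{Step 3: The detectors.}
Let $J_0=\Gamma_{q_0}$ and $J_\nu=\chi_\nu\Gamma_{q_\nu}\chi_\nu$ for $\nu\in I$. By Lemma~\ref{support}, $J_0$ has the claimed localization, and
$$J_\nu\equiv\Gamma_{q_\nu},\qquad\DD J_\nu\equiv\chi_\nu(\DD\Gamma_{q_\nu})\chi_\nu .$$
Since $\sum q_\nu=1$, the sum of all $J_\nu$ is as claimed. Property (i) of a detector is evident.

For (ii), take $Y=L'\chi_\nu Y_0\chi_\nu+ct^{-\epsilon}$ with suitable $c,\epsilon>0$. By \eqref{eq:Y0}, we have $Y\geq0$ and $\pm\DD J_\nu\leq Y$. Since $Y_0\succeq0$ almost commutes with functions of $y$, we have $Y_0\succeq\chi_\nu Y_0\chi_\nu$. This gives \eqref{eq:smooth} along the flow of $\tilde H$.

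Finally, let $a=a(\nu)$, and carry out Step 2 with $H_a$ in place of $H$. This produces a family $Y_0^a$ that satisfies \eqref{eq:smooth} along the flow of $\tilde H_a$. By \eqref{eq:delete}, the families $u_\mu,\sigma_\mu,g$ agree up to $\equiv$ with their counterparts for $H_a$ after multiplication by $\chi_\nu$. By Duhamel's formula, so do their functions. Hence $\chi_\nu Y_0\chi_\nu\equiv\chi_\nu Y_0^a\chi_\nu$, and \eqref{eq:smooth} also holds for $Y$ along the flow of $\tilde H_a$.
\end{proof}

\section{States with vanishing relative velocities}\label{s:bound}

\begin{proposition}\label{bound}
Let $\psi=\one(K\leq\delta_*/2)\psi$, and suppose that $\one(\fm(y)>s)\me{-itH}\psi\to0$ for every $s>0$. If $r_*$ is small enough, then $\psi\in\ch^{\rm b}$.
\end{proposition}

\begin{proof}
Let $\|\psi\|=1$ and $\psi_t=\me{-itH}\psi$. Let $\omega$ be a weak-$*$ cluster point, as $t\to\infty$, of the states $Q\mapsto t^{-1}\int_0^t\langle\psi_{t'},Q\psi_{t'}\rangle dt'$ on $\mathcal B(\ch)$. Then $\omega([\tilde H,Q])=0$ for all bounded $Q$. We shall show that $\omega$ describes bound clusters with a common velocity.

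\smallskip\noindent\textbf{Step 1: A virial identity.}
Let $\mathcal R=I-2|k_*|^{-2}k_*\otimes k_*$ and $g=g_1(K)$. Define the energies of the single particles and the observables $\pi_j\in\mathfrak B_1$ by
$$
\varepsilon_j=|p_j|^\alpha-\frac12\sum_{l\neq j}\frac{\kappa_{jl}}{|x_j-x_l|^\alpha},\qquad
\pi_j=\mathcal R\big((gHg)(gp_jg)-(gPg)(g\varepsilon_jg)\big).
$$
Then $\sum_j\pi_j=0$. If $B\in a$, then
\begin{equation}\label{eq:piB}
\pi_B^a=g_1(K_a)^4\,\mathcal R(H_aP_B-PH_B),
\end{equation}
which commutes with $\tilde H_a$.

Put $\mathcal A=\sum_jx_j\cdot\pi_j$ and $\dot\pi_j=i[\tilde H,\pi_j]$. By \eqref{eq:lovasz}, on $\mathcal D(\langle x\rangle)$,
$$\dot{\mathcal A}:=i[\tilde H,\mathcal A]=\sum_j\tilde v_j\cdot\pi_j+\sum_{m=1}^d\sum_B\gamma_B(x^m)\,\dot\pi_B^m .$$
For $a=\{B,B^c\}$ we have $\gamma_B\leq|x|_a$. Moreover, $\one(|x|_a\geq R)\dot\pi_B=O(R^{-\alpha})$ by \eqref{eq:L2} and \eqref{eq:piB}. A dyadic summation gives
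\begin{equation}\label{eq:tail}
\one(|x|_a\geq R)\,\gamma_B\dot\pi_B=O(R^{1-\alpha}).
\end{equation}
In particular, $\dot{\mathcal A}$ is bounded.

Let $\psi'\in\mathcal D(\langle x\rangle)$ be a unit vector and $\psi'_t=\me{-it\tilde H}\psi'$. Then $\limsup\|y\psi'_t\|\leq\|\tilde v\|$. Write $\mathcal A=\sum_j(x_j-x_1)\cdot\pi_j$, and insert a smooth cutoff to the region where the relative coordinates of $y$ are small. By the hypothesis and \eqref{eq:L1},
$$\limsup_{t\to\infty}t^{-1}|\langle\psi'_t,\mathcal A\psi'_t\rangle|=O(\|\psi-\psi'\|).$$
The left side is also the upper limit of the modulus of the time average of $\dot{\mathcal A}$ along $\psi'_t$. Letting $\psi'\to\psi$ gives
\begin{equation}\label{eq:virial}
\omega(\dot{\mathcal A})=0 .
\end{equation}

\smallskip\noindent\textbf{Step 2: Decomposition into clusters.}
Let $\varrho$ be the GNS representation of $\omega$, with cyclic vector $\Omega$. As $R\to\infty$, the projections $\varrho(\one(|x_j-x_l|\leq R))$ increase strongly to projections $e_{jl}$. These commute with the images of all multiplication operators, and $e_{jl}e_{lm}\leq e_{jm}$. For a partition $a$, let $e_a$ be the product of the $e_{jl}$ over pairs inside a cluster and of the $1-e_{jl}$ over the remaining pairs. Then $\sum_ae_a=1$.

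Each $e_a$ is a strong limit of $\varrho(\chi_R)$ for some real $\chi\in\mathcal F$. So Lemma~\ref{local} shows that $e_a$ commutes with $\varrho(b)$, and that $e_a\varrho(b)=e_a\varrho(b^a)$, for all $b\in\mathfrak B$. By \eqref{eq:tail}, both statements extend to $\dot{\mathcal A}$. Put
$$\omega_a(Q)=\langle e_a\Omega,\varrho(Q)e_a\Omega\rangle=\lim_{R\to\infty}\omega(\chi_RQ\chi_R).$$
Since $[\tilde H,\chi_R]\to0$, we have $\omega_a([\tilde H_a,Q])=\omega_a([\tilde H,Q])=0$ for all bounded $Q$. Also $\varrho(g_1(K_a))e_a\Omega=e_a\Omega$. Hence $\omega_a$ is invariant under $\me{itH_a}$.

The functional $\omega_a$ defines a joint distribution $\mu_a$ of the operators $(P_C,H_C)_{C\in a}$. It is supported in the compact set where $g_1(K_a)=1$. Approximating by sums of products $\phi(P)f(H)$, we obtain, for continuous $c$ with compact support,
\begin{equation}\label{eq:distr}
\langle\psi,c(P,H)\psi\rangle=\sum_a\int c(P,H_a)\,d\mu_a .
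\end{equation}

\smallskip\noindent\textbf{Step 3: Internal coordinates do not contribute.}
Let $Z=\sum(x_j-x_l)\cdot b_{jl}+b_0$, where the sum runs over pairs inside clusters of $a$ and all coefficients are bounded. Suppose that $\dot Z=i[\tilde H_a,Z]$ is bounded. We claim that $\omega_a(\dot Z)=0$.

Let $\chi\in\mathcal F$ be the product of the cutoffs $F(|x_j-x_l|)$ over these pairs. Then $\chi_RZ$ is bounded, so
$$0=\omega_a(\chi_R\dot Z)+\omega_a(i[\tilde H_a,\chi_R]Z).$$
The first term tends to $\omega_a(\dot Z)$. For the second, apply \eqref{eq:L1} to the function $(x_j-x_l)\chi\in\mathcal F$. This gives
$$i[\tilde H_a,\chi_R](x_j-x_l)=R^{-1}(x_j-x_l)(\nabla\chi)_R\cdot\tilde v^a+O(R^{1-\alpha}).$$
The function multiplying $\tilde v^a$ is uniformly bounded, and it vanishes where all internal distances are at most $R$. Hence its image under $\varrho$, applied to $e_a\Omega$, tends to zero. This proves the claim.

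Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis, and take
$$Z=\sum_jx_j\cdot\pi_j^a-\sum_{C\in a}\sum_{m=1}^dX^a_{C,\mathbf e_m}\,(\mathbf e_m\cdot\pi_C^a).$$
By Lemma~\ref{centers}, the coefficients of the $x_j$ sum to zero over each cluster. So $Z$ has the required form, and $\dot Z=\dot{\mathcal A}^a-\sum_CV_C\cdot\pi_C^a$. Thus \eqref{eq:virial} becomes
\begin{equation}\label{eq:virial2}
\sum_a\int\sum_{C\in a}V_C\cdot\pi_C^a\,d\mu_a=0 .
\end{equation}

\smallskip\noindent\textbf{Step 4: All clusters have the same velocity.}
Let $V=\alpha H_aP/|P|^2$, and write $z^\star=z/|z|^2$ for the inversion. Then $P_C=\alpha H_CV_C^\star$ and $P=\alpha H_aV^\star$. Using \eqref{eq:piB} and $\sum_C\pi_C^a=0$, we find on $\supp\mu_a$ that
$$\sum_CV_C\cdot\pi_C^a=\alpha H_a\sum_CH_C\,(V_C-V)\cdot\mathcal R(V_C^\star-V^\star).$$
The differential of the inversion at $w_*$ is $|w_*|^{-2}\mathcal R$. By \eqref{eq:near}, for small $r_*$ the right side is therefore $\gtrsim\sum_C|V_C-V|^2$. This is our last condition on $r_*$.

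By \eqref{eq:virial2}, we have $V_C=V$ for all $C\in a$, $\mu_a$-almost everywhere. Since $V_C=\alpha M_C^{1-\alpha}|P_C|^{\alpha-2}P_C$, the ratios $P_C/M_C$ then coincide with one another and with $P/M_a$, where $M_a=(|P|^\alpha/H_a)^{1/(\alpha-1)}$. Summing the $P_C$ gives
\begin{equation}\label{eq:mass}
M_a=\sum_{C\in a}M_C\qquad\mu_a\text{-almost everywhere.}
\end{equation}

\smallskip\noindent\textbf{Step 5: All clusters are bound.}
Let $C\in a$ with $|C|\geq2$. Let $\Sigma$ be a compact set containing no eigenvalue of $M_C$. Let $f_n=f_n(M_C)$, where the continuous functions $f_n\leq1$ decrease to $\one_\Sigma$. Let $c=c(P_C,H_C)$ be a continuous cutoff with values in $[0,1]$, equal to one on $\supp\mu_a$, with compact support avoiding $P_C=0$. Let $\one_R$ be the indicator of the set where all distances within $C$ are at most $R$. Since $\varrho(\one_R)e_a\Omega\to e_a\Omega$,
$$\mu_a(M_C\in\Sigma)\leq\omega_a(cf_n)\leq\omega_a(f_nc\one_Rcf_n)^{1/2}+o(1)$$
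as $R\to\infty$, uniformly in $n$.

Fix $R$. By invariance, we may replace $f_nc\one_Rcf_n$ by its average over $[0,t]$ under the flow of $H_C$. In each fiber, after the equivalence \eqref{eq:fiber}, we have $c\one_Rc\leq cGc$, where
$$G=\one(H_C(e)\leq R')\,\one_{R'}\,\one(H_C(e)\leq R')$$
and $R'$ does not depend on the fiber. The operator $G$ is compact by Rellich's theorem, so $f_nGf_n\to\one_\Sigma G\one_\Sigma$ in norm. By the RAGE theorem \cite[Section~5.4]{CFKS}, time averages of a compact operator, restricted to the continuous subspace, tend to zero in norm. The convergence is uniform in the fiber, since $|P_C|$ is bounded from below on $\supp c$. Letting $n$, then $t$, then $R$ tend to infinity gives $\mu_a(M_C\in\Sigma)=0$.

Thus $M_C$ takes its values in the countable set of its eigenvalues, $\mu_a$-almost everywhere. By \eqref{eq:distr} and \eqref{eq:mass}, the spectral measure of $M$ in the state $\psi$ is concentrated on a countable set. This means $\psi\in\ch^{\rm b}$.
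\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

The constants are chosen in the order $r_0,r_*,c_2,\tau$. We argue by induction on $N$, the case of one particle being trivial, and we take $\tau$ no larger than its values for fewer particles. By complex conjugation, it suffices to consider $t\to+\infty$.

We shall use the following remark. Let $k=(k_*,\dots,k_*)$, and suppose that $\one(K_{a,k}\leq\delta_*)\one(H_a\geq1)\neq0$. For small $r_*$, Lemma~\ref{low} then gives $N|k_*|^\alpha\geq1/2$. So $|k_*|\geq1/(2N)$, and Sections~\ref{s:comoving} and~\ref{s:bound} apply.

\smallskip\noindent\textbf{Step 1: Existence.}
Let $a\neq a_{\max}$. By density and scaling, it suffices to consider $\phi\in\ch_1(H_a)$ of the following kind. It is a joint eigenvector of the $M_C$, $C\in a$. Its cluster momenta $(P_C)_{C\in a}$ lie in a small closed ball on which the velocities $V_C$ are nonzero and pairwise distinct.

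On such vectors, $\me{-itH_a}$ acts as a Fourier multiplier. Let $\phi_t=\me{-itH_a}\phi$, and let $\mathbf V=(V_{C(j)})_{j\leq N}$, where $C(j)$ is the cluster containing $j$. Then, as for free particles,
\begin{equation}\label{eq:velocity}
\chi(y)\phi_t-\me{-itH_a}\chi(\mathbf V)\phi\to0,\qquad\chi\in C_c^\infty .
\end{equation}
We take the ball so small that on it $\mathbf V$ oscillates by less than $r_{N^2}/2$, and every $K_{a,k}$ by less than $\delta_{N^2}/4$.

Let $a'\neq a_{\max}$ be coarser than or equal to $a$. By the induction hypothesis, $\phi_t$ is $H_{a'}$-asymptotic, and the limit lies in $\ch_1(H_{a'})$. So Lemma~\ref{transfer}(2) shows that
\begin{equation}\label{eq:exist}
J\phi_t\ \text{is $H$-asymptotic for every $a'$-detector $J$.}
\end{equation}

Apply Proposition~\ref{cells} to $\phi$ and the Hamiltonian $H_a$, and let $(a',k,i)$ be the resulting cell. By \eqref{eq:velocity}, some value of $\mathbf V$ lies within $r_i/2$ of $w$. Hence $a'$ is coarser than or equal to $a$, and the operator in that proposition is $K_{a,k}$. By the choice of the ball,
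$$|\mathbf V-w|<r_i,\qquad K_{a,k}\leq\delta_i/2$$
on the whole momentum support of $\phi$. Moreover, $g(K_{a',k})\phi_t-g(K_{a,k})\phi_t\to0$ for all $g\in C_c^\infty$, by \eqref{eq:velocity} and \eqref{eq:delete}.

If $a'\neq a_{\max}$, then the observable of the cell satisfies $\Pi\phi_t-\phi_t\to0$. By \eqref{eq:exist}, $\phi_t$ is $H$-asymptotic.

If $a'=a_{\max}$, we apply Proposition~\ref{split} with $s$ so small that $\fm(\mathbf V)>3s$ on the ball. Then $J_0\phi_t\to0$, and so $\phi_t-\sum_{\nu\in I}J_\nu\phi_t\to0$. If $a(\nu)$ splits a cluster of $a$, then $J_\nu\phi_t\to0$ by \eqref{eq:velocity}. The remaining terms are $H$-asymptotic by \eqref{eq:exist}. This proves Item (1).

For different partitions, including $a_{\max}$, the ranges of $\mathbf V$ are disjoint. Hence \eqref{eq:velocity} also shows that the ranges of the $W_a^+$ are mutually orthogonal.

\smallskip\noindent\textbf{Step 2: Completeness.}
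Let $\mathcal K$ be the orthogonal complement of $\ch^{\rm b}+\ch_{\rm scat}$. It is invariant under dilations and under functions of $(P,H)$. Suppose $\mathcal K\neq\{0\}$. By scaling, there is a nonzero $\psi\in\mathcal K\cap\ch_1(H)$. Let $(a,k,i)$ and $\chi$ be given by Proposition~\ref{cells}.

If $a\neq a_{\max}$, then the observable of the cell satisfies $\Pi\me{-itH}\psi\to0$ by Lemma~\ref{transfer}(1). Since $\chi(y)\Pi\equiv g(K_{a,k})^2\chi(y)$, this contradicts Proposition~\ref{cells}.

Hence $a=a_{\max}$. Since $\chi(y)$ almost commutes with smooth functions of $K=K_{a_{\max},k}$, the vector $\psi'=\one(K\leq\delta_*/2)\psi\in\mathcal K$ is nonzero. Let $\psi'_t=\me{-itH}\psi'$ and $s>0$. Lemma~\ref{maxvel}, Proposition~\ref{split}, and Lemma~\ref{transfer}(1) give $\psi'_t-J_0\psi'_t\to0$. Therefore $\one(\fm(y)>3s)\psi'_t\to0$. As $s$ is arbitrary, Proposition~\ref{bound} shows that $\psi'\in\ch^{\rm b}$, a contradiction. Thus $\mathcal K=\{0\}$.

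By the induction hypothesis, every orbit $\me{-itH_a}\phi$ with $a\neq a_{\max}$ is asymptotic to a sum $\sum_{a'}\me{-itH_{a'}}\phi_{a'}$. Here $a'$ runs over the refinements of $a$, and $\phi_{a'}\in\ch^{\rm b}_{a'}$. So $\ch_{\rm scat}$ is contained in the sum of the ranges of the $W^+_{a'}$. Since $\ran W^+_{a_{\max}}=\ch^{\rm b}$, Item (2) follows.

\smallskip\noindent\textbf{Step 3: The spectrum.}
The wave operators intertwine $|P|^{-\alpha}H_a$ and $|P|^{-\alpha}H$. Let $a\neq a_{\max}$. On a joint eigenspace $M_C=m_C$, $C\in a$, the first operator is multiplication by
$$\Big|\sum_CP_C\Big|^{-\alpha}\sum_Cm_C^{1-\alpha}|P_C|^\alpha .$$
This function is real-analytic and nonconstant on a connected open set of full measure. The multiplication operator is therefore absolutely continuous. By Item (2), $|P|^{-\alpha}H$ has no singular continuous spectrum. By \eqref{eq:fiber}, this operator is unitarily equivalent to $1\otimes H(e)$, and Item (3) follows. \qed

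\appendix

\section{Proof of Proposition~\ref{pairs}}

Let $z=x_j-x_l$ and $q=-i\nabla_z$. Then
$$H_C(P)=|P/2+q|^\alpha+|P/2-q|^\alpha-\kappa_{jl}|z|^{-\alpha}.$$
The operator $|z|^{-\alpha/2}\langle q\rangle^{-\alpha}$ is compact. Indeed, by Hardy's inequality with a slightly larger exponent, the contribution of $|z|<\epsilon$ tends to zero in norm as $\epsilon\to0$. So the resolvents with and without the potential differ by a compact operator. By Weyl's theorem, the essential spectrum of $H_C(P)$ is $[2|P/2|^\alpha,\infty)$.

For $P\neq0$ there is $c_P$ such that
$$|P/2+q|^\alpha+|P/2-q|^\alpha-2|P/2|^\alpha\leq c_P|q|^2,\qquad q\in\R^d .$$
Take any finite-dimensional subspace of $C_c^\infty(\R^d)$ and dilate it by a factor $R$. On the unit vectors of the dilated space, the form of $H_C(P)-2|P/2|^\alpha$ is at most $c'R^{-2}-c''R^{-\alpha}$ with $c''>0$. This is negative for large $R$, because $\alpha<2$. The min-max principle completes the proof. \qed

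\end{document}
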